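\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dee}{\,\mathrm{d}}

\begin{document}

\title{Entropy and optimal enhanced dissipation\\ for time-periodic velocity fields on $\T^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
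\maketitle

\begin{abstract}
We study the advection-diffusion equation on $\T^d$ for an arbitrary time-periodic, divergence-free $C^2$ velocity field, and determine the behavior of every solution on the timescale $|\log\nu|$, where $\nu$ is the diffusivity. At time $s|\log \nu|$, with at most countably many $s$ excepted, the solution is asymptotic in $L^2$ to the inviscid evolution of a conditional expectation of the datum. The conditioning is along the stable manifolds that contract at a rate larger than $1/(2s)$. It follows that all data are dissipated on this timescale if and only if the flow has the Kolmogorov property. For weakly mixing flows without zero Lyapunov exponents we prove that the decay is uniform on bounded subsets of $L^p$ for every $p>2$. In two dimensions this condition is also necessary, and we find the exact time at which the uniform decay occurs. In particular, there are $C^\infty$ time-periodic flows on $\T^2$ whose dissipation time from $L^p$ to $L^2$ has the optimal order $|\log\nu|$ for every $p>2$.
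\end{abstract}

\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}\label{sec:intro}

A scalar that diffuses while it is carried by an incompressible fluid on the torus $\T^d=\R^d/\Z^d$, $d\ge2$, solves
\begin{equation}\label{eq:ad}
\begin{cases}
\partial_t f+u\cdot\nabla f=\nu\Delta f,\\
f|_{t=0}=f_0 .
\end{cases}
\end{equation}
Throughout the paper $u$ is divergence free, has period one in time, and is a bounded, piecewise continuous function of time with values in $C^2(\T^d)$. Steady fields are included. We write $f^\nu$ for the solution, $m$ for Lebesgue measure, $\bar f_0$ for the conserved mean, $\phi_t$ for the flow map of $u$, and
\[
T=\phi_1 .
\]
Thus $T$ is a $C^2$ diffeomorphism that preserves $m$.

The heat equation needs a time of order $\nu^{-1}$ to remove the variance of $f_0$. Stirring shortens this time by creating small scales. Since it creates them at most exponentially fast, a fixed datum keeps its variance until a time of order $|\log\nu|$. We are interested in the flows for which this shortest possible time is enough.

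\begin{definition}\label{def:optimal}
A datum $f_0\in L^2$ is {\bf dissipated in logarithmic time} if
\[
\lim_{s\to\infty}\ \limsup_{\nu\to0}\ \big\|f^\nu(s|\log\nu|)-\bar f_0\big\|_{L^2}=0 .
\]
For $p\in[2,\infty]$, the field $u$ is {\bf optimally dissipating on $L^p$} if
\[
\lim_{s\to\infty}\ \limsup_{\nu\to0}\ \sup_{\|f_0\|_{L^p}\le1}\big\|f^\nu(s|\log\nu|)-\bar f_0\big\|_{L^2}=0 .
\]
\end{definition}

For $p=2$ this is equivalent, by iteration, to enhanced dissipation at the rate $c/|\log\nu|$. Elgindi, Liss and Mattingly \cite{ELM} proved it for a time-periodic Lipschitz field on $\T^2$ made of two sawtooth shears. Their example raises two questions. The first is which property of the particle trajectories is responsible for dissipation in logarithmic time. The second is whether a smooth time-periodic field on $\T^2$ can have it. The proof in \cite{ELM} depends on uniform hyperbolicity, which is unavailable for such fields because no Anosov diffeomorphism of $\T^2$ is isotopic to the identity.

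Our answer to the first question is expressed through the strong stable sets
\begin{equation}\label{eq:W}
W_\lambda(x)=\Big\{y\in\T^d:\ \limsup_{n\to\infty}\frac1n\log|T^nx-T^ny|<-\lambda\Big\},\qquad \lambda\ge0,
\end{equation}
where $|x-y|$ is the distance on the torus. For each $\lambda$ these sets partition $\T^d$. Let $\B_\lambda$ be the $\sigma$-algebra of measurable sets that agree, up to a null set, with a union of sets $W_\lambda(x)$, and let
\[
\Pi_\lambda g=\EE[\,g\,|\,\B_\lambda]
\]
be the orthogonal projection onto $L^2(\B_\lambda)$. The $\sigma$-algebras $\B_\lambda$ increase with $\lambda$ and contain all measurable sets once $\lambda$ is large. The smallest one, $\B_0$, is the Pinsker $\sigma$-algebra of $T$, that is, its largest factor of zero entropy \cite{Pesin77,LY1}.

Our first result describes every solution of \eqref{eq:ad} on the logarithmic timescale. It makes no assumption on the dynamics.

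\begin{theorem}\label{thm:profile}
Let $s>0$ and $\lambda=1/(2s)$, and suppose that $-\lambda$ is a Lyapunov exponent of $T$ only on a null set. If $f_0\in L^2$ and $n=n_\nu$ are integers with $n/|\log\nu|\to s$, then
\begin{equation}\label{eq:profile}
\lim_{\nu\to0}\big\|f^\nu(n)-(\Pi_\lambda f_0)\circ\phi_n^{-1}\big\|_{L^2}=0 .
\end{equation}
In particular, $\|f^\nu(s|\log\nu|)\|_{L^2}\to\|\Pi_\lambda f_0\|_{L^2}$.
\end{theorem}

The hypothesis excludes at most countably many $s$, and at most $d-1$ values when $T$ is ergodic. In the ergodic case the energy, as a function of $t/|\log\nu|$, converges to a staircase whose steps can only be located at the points $1/(2|\chi|)$ with $\chi$ a negative exponent. Letting $s\to\infty$ gives a characterization. Recall that $T$ has the \emph{Kolmogorov property} if its Pinsker $\sigma$-algebra is trivial.

\begin{corollary}\label{cor:K}
A datum $f_0$ is dissipated in logarithmic time if and only if $\Pi_0f_0$ is constant. Consequently:
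\begin{enumerate}
\item[(a)] Every datum is dissipated in logarithmic time if and only if $T$ has the Kolmogorov property.
\item[(b)] Some datum loses a positive fraction of its energy by a time $O(|\log\nu|)$ if and only if $T$ has positive metric entropy.
\item[(c)] If $u$ is optimally dissipating on $L^p$ for some $p\in[2,\infty]$, then $T$ is mixing of all orders.
\end{enumerate}
\end{corollary}

Our second result is uniform in the datum. We call a $T$-invariant set $A$ of positive measure a \emph{chaotic component} if $T|_A$ is weakly mixing and has no zero Lyapunov exponent. We then write $\chi^+$ for the smallest positive exponent on $A$ and $-\chi^-$ for the largest negative one. When $d=2$ the two numbers agree and we call them $\chi$.

\begin{theorem}\label{thm:uniform}
Let $A$ be a chaotic component, and let $n=n_\nu$ be integers with $n/|\log\nu|\to s\in(0,\infty)$.
\begin{enumerate}
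\item[(a)] If $s>\frac1{2\chi^+}+\frac1{2\chi^-}$, then for every $p\in(2,\infty]$,
\[
\lim_{\nu\to0}\ \sup_{\|f_0\|_{L^p}\le1}\Big\|f^\nu(n)-\frac1{m(A)}\int_Af_0\dee m\Big\|_{L^2(A)}=0 .
\]
\item[(b)] If $d=2$ and $s<1/\chi$, there are mean-zero data $f_0^\nu$ with $|f_0^\nu|=\one_A$ whose solutions satisfy $\|f^\nu(n)\|_{L^2(A)}^2\to m(A)$.
\end{enumerate}
\end{theorem}

In two dimensions the worst bounded datum therefore survives until time $|\log\nu|/\chi$, and no longer. This is twice the time that Theorem~\ref{thm:profile} gives for a fixed datum. Together, the theorems answer the second question for every $p>2$.

\begin{corollary}\label{cor:2D}
For $d=2$ the following are equivalent:
\begin{enumerate}
\item[(a)] $T$ is weakly mixing and has positive metric entropy;
\item[(b)] every datum is dissipated in logarithmic time;
\item[(c)] $u$ is optimally dissipating on $L^p$ for every $p\in(2,\infty]$.
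\end{enumerate}
There exist time-periodic fields $u\in C^\infty(\R\times\T^2)$ with these properties.
\end{corollary}

\begin{remark}\label{rem:endpoint}
We do not reach the endpoint $p=2$, and we prove no rate of mixing. As far as we know, it remains open whether a smooth time-periodic field on $\T^2$ can be optimally dissipating on $L^2$, or exponentially mixing. For the fields of Corollary~\ref{cor:2D}, the only possible obstruction at $p=2$ comes from data whose energy concentrates on sets of vanishing measure. Our regularity assumption also excludes the sawtooth field of \cite{ELM}, so the main theorem of that paper is not a special case of ours.
\end{remark}

\begin{remark}\label{rem:pulsed}
Theorems~\ref{thm:profile} and~\ref{thm:uniform} also hold for the pulsed diffusion $g\mapsto e^{\nu\Delta}(g\circ T^{-1})$ of any volume-preserving $C^2$ diffeomorphism $T$ of $\T^d$. Indeed, the equation enters the proofs only through Lemma~\ref{lem:noise}, which holds in that setting. An example is the Chirikov standard map. By the recent preprints \cite{OpenAI,Slijepcevic} it has positive entropy at large parameters, and hence some iterate has a chaotic component.
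\end{remark}

\subsection{Previous results}

\subsubsection{PDE literature}

The flows that dissipate in time $o(\nu^{-1})$ were characterized by Constantin, Kiselev, Ryzhik and Zlato\v{s} \cite{CKRZ}. They are those without nonconstant $H^1$ eigenfunctions. This was extended to time-periodic fields in \cite{KSZ} and to individual data in \cite{Zlatos}. Quantitative bounds have mostly been derived from a rate of mixing. The arguments of \cite{CDE,FengIyer} turn exponential mixing into a dissipation time $O(|\log\nu|^2)$.

The optimal order $|\log\nu|$ is known for several random fields \cite{BBPS,CIS,Melzi,ACF} and for the deterministic field of \cite{ELM}. For pulsed diffusions, Fannjiang and Wo{\l}owski \cite{FW} computed the dissipation time of toral automorphisms by Fourier series and expressed it in terms of entropy. Anosov maps are treated in \cite{FNW}. A smooth steady exponential mixer on $\T^3$ was recently constructed in \cite{JiangZhang}.

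\subsubsection{Chaotic dynamics literature}

We rely on Pesin theory for smooth invariant measures \cite{Pesin76,Pesin77,Ruelle,LS,LY1,LY2,PughShub,BarreiraPesin}. The facts we need are stated in Section~\ref{sec:pesin}. The smooth examples in Corollary~\ref{cor:2D} are the Bernoulli diffeomorphisms of Katok \cite{Katok}. In dimensions three and higher, Corollary~\ref{cor:K} applies to the steady Bernoulli flows of \cite{HPT}.

Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKRH} proved that exponential mixing implies the Bernoulli property. Corollary~\ref{cor:K}(c) is a statement of the same kind, with a hypothesis on dissipation instead of mixing.

\subsubsection{Comparison with existing works}

Corollary~\ref{cor:K} does for the timescale $|\log\nu|$ what \cite{CKRZ,KSZ,Zlatos} do for the timescale $\nu^{-1}$, with the Pinsker factor in the role of the $H^1$ eigenfunctions. Unlike the quantitative results above, it needs no rate of mixing, no randomness and no uniform hyperbolicity, and its condition is necessary as well as sufficient.

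The idea that a scalar decays when stretching has brought it to the scale $\sqrt\nu$ goes back to Batchelor \cite{Batchelor}. Theorem~\ref{thm:profile} identifies which part of the scalar reaches that scale at each time. The closest earlier result that we know is \cite{FW}, for linear maps. We know of no earlier smooth time-periodic field on $\T^2$ for which bounded data were shown to be dissipated uniformly in logarithmic time.

\subsection{Discussion of the proof}

Write $\eps=\sqrt\nu$ and $L=\log(1/\eps)$.

\subsubsection{Blocks of logarithmic length}

A diffusing particle does not follow a trajectory of $u$ for the whole time of interest. It does follow one for a time $\eta L$ when $\eta$ is small, and on such a block the dynamics is nearly linear at scales close to $\eps$. The time of interest consists of a \emph{bounded} number of blocks. An error $o(1)$ on each block is therefore acceptable, and this is why almost-everywhere statements without rates suffice.

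\subsubsection{Growth of frequencies}

The main step for Theorem~\ref{thm:profile} is to show that if $g$ is constant on the sets $W_\lambda(x)$, then $g\circ T^{-n}$ is close to a function with Lipschitz constant about $e^{\lambda n}$. The function $g$ is only measurable, so we cannot differentiate it. We instead choose a new Lipschitz approximation after each block. In the slowly contracted directions its gradient is controlled by the chain rule. In the other directions we use that it is close to a function that is constant along leaves. It follows that diffusion does not affect $g$ before time $L/\lambda$.

\subsubsection{Dissipation, one layer at a time}

If $\Pi_\lambda g=0$, then $g\circ T^{-n}$ has cancellations between points at distance less than $e^{-\lambda n}$. We would like diffusion to destroy it at time $L/\lambda$, but the noise may have disturbed the cancellations earlier. To avoid this we split $g$ into layers $(\Pi_{\lambda'}-\Pi_\lambda)g$ with $\lambda'$ close to $\lambda$. By the previous step, each layer ignores the noise until shortly before it is due to be destroyed. Only one short block of noisy dynamics then has to be analyzed.

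\subsubsection{Uniform estimates}

For Theorem~\ref{thm:uniform} we test the solution against a second bounded function. After a short time, the solution varies slowly along unstable manifolds. For the same reason the test function, evolved by the adjoint equation, varies slowly along stable manifolds. When there is no zero exponent, every displacement caused by the noise splits into two parts, each of which is invisible to one of the two functions. This allows us to remove the noise from all but the two ends of the time interval. The remaining deterministic problem is solved by a form of the Hopf argument, close to those in \cite{OW,Coudene}.

\subsection{Outline of the article}

In Section~\ref{sec:main} we state three lemmas and deduce all our results from them. Section~\ref{sec:dynamics} contains the estimates that come from absolute continuity, including the third lemma. The first two lemmas are proved in Section~\ref{sec:blocks}. Standard bounds on the stochastic flow are collected in Appendix~\ref{app}.

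\section{Proof of Theorems~\ref{thm:profile} and~\ref{thm:uniform}}\label{sec:main}

We keep the notation $\eps=\sqrt\nu$ and $L=\log(1/\eps)=\frac12|\log\nu|$. Let
\[
Ug=g\circ T^{-1},
\]
and let $P$ be the solution operator of \eqref{eq:ad} from time $0$ to time $1$, so that $f^\nu(n)=P^nf_0$. Its adjoint for the $L^2$ pairing $\langle\cdot,\cdot\rangle$ is $P^*$. Both $P$ and $P^*$ preserve positivity and constants and are contractions on every $L^p$. We write $\|\cdot\|_p$ for the $L^p$ norm. The constant $\Lambda\ge1$ depends only on $u$ and is fixed in Lemma~\ref{lem:noise}. Limits as $\nu\to0$ are checked along arbitrary sequences.

\subsection{The three main lemmas}

For a function with $|g|\le1$ we measure the content at frequencies above $M$ by
\[
D(g,M)=\inf\big\{\|g-G\|_1:\ |G|\le1,\ \Lip(G)\le M\big\}.
\]
For fixed $g$ we have $D(g,M)\to0$ as $M\to\infty$. The first lemma bounds the growth of frequencies.

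\begin{lemma}\label{lem:frequency}
Let $\lambda\ge0$ and $\delta>0$. If $g$ is $\B_\lambda$-measurable and $|g|\le1$, then
\[
\lim_{N\to\infty}\ \max_{0\le k\le N}D\big(U^kg,\,e^{(\lambda+\delta)N}\big)=0 .
\]
\end{lemma}

The second lemma removes the noise from the middle of a time interval.

\begin{lemma}\label{lem:removal}
Let $A$ be a chaotic component, $S<\infty$, $0<\kappa\le1/(10\Lambda)$, and $q=\lceil\kappa L\rceil$. For $|f|\le1$ and $|g|\le\one_A$ put $f_1=P^{q+1}f$ and $g_1=(P^*)^{q+1}g$. Then, as $\nu\to0$,
\[
\big\langle(P^n-U^n)f_1,\,g_1\big\rangle\to0,
\]
uniformly in $f$, $g$ and $0\le n\le SL$.
\end{lemma}

The third lemma concerns only the map $T$. We write $W^s=W_0$, and $W^u$ for the same object defined with $T^{-1}$.

\begin{lemma}\label{lem:independence}
Let $A$ be a chaotic component, and let $F_i,G_i$ be continuous functions bounded by one. Suppose that for almost every $x\in A$, as $i\to\infty$,
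\[
F_i(x)-F_i(y)\to0\quad\text{for all }y\in W^u(x),\qquad G_i(x)-G_i(y)\to0\quad\text{for all }y\in W^s(x).
\]
Then
\[
\int_AF_iG_i\dee m-\frac1{m(A)}\int_AF_i\dee m\int_AG_i\dee m\to0 .
\]
\end{lemma}

\subsection{Probabilistic preliminaries}

Let $B_t$ be a standard Brownian motion in $\R^d$, and let $X_t$ be the stochastic flow
\begin{equation}\label{eq:SDE}
X_t(x)=x+\int_0^tu(\tau,X_\tau(x))\dee\tau+\sqrt{2\nu}\,B_t .
\end{equation}
Each $X_t$ is a volume-preserving diffeomorphism. By periodicity of $u$,
\begin{equation}\label{eq:rep}
P^ng=\EE\,g\circ X_n^{-1},\qquad (P^*)^ng=\EE\,g\circ X_n .
\end{equation}
The following bounds are proved in Appendix~\ref{app}. We use the norm $\|R\|_{C^1}=\|R\|_\infty+\|DR\|_\infty$.

\begin{lemma}\label{lem:noise}
There is $\Lambda\ge1$ such that for all $\nu\in(0,1)$ and all integers $n\ge0$:
\begin{enumerate}
\item[(a)] $\|DT^{\pm n}\|_\infty+\|D^2T^{\pm n}\|_\infty\le e^{\Lambda n}$;
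\item[(b)] $X_n^{\pm1}=T^{\pm n}+R_n^\pm$, where $R_n^\pm:\T^d\to\R^d$ satisfies $\EE\|R_n^\pm\|_{C^1}\le\eps e^{\Lambda n}$;
\item[(c)] $Pg$ and $P^*g$ have Lipschitz constant at most $\Lambda\eps^{-1}\|g\|_\infty$.
\end{enumerate}
\end{lemma}

We record two consequences. By \eqref{eq:rep} and (b), for Lipschitz $G$,
\begin{equation}\label{eq:close}
\|P^\ell G-U^\ell G\|_\infty\le\eps e^{\Lambda\ell}\,\Lip(G).
\end{equation}
Next, (b) gives $\EE|X_qx-X_qy|\le|T^qx-T^qy|+\eps e^{\Lambda q}|x-y|$. Applying \eqref{eq:rep} to the Lipschitz function $P^*g$, we obtain for $|g|\le1$
\begin{equation}\label{eq:modulus*}
\big|(P^*)^{q+1}g(x)-(P^*)^{q+1}g(y)\big|\le\Lambda\eps^{-1}|T^qx-T^qy|+\Lambda e^{\Lambda q}|x-y| .
\end{equation}
In the same way,
\begin{equation}\label{eq:modulus}
\big|P^{q+1}g(x)-P^{q+1}g(y)\big|\le\Lambda\eps^{-1}|T^{-q}x-T^{-q}y|+\Lambda e^{\Lambda q}|x-y| .
\end{equation}
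Finally, if $0=k_0<k_1<\dots<k_J=n$ and $\ell_i=k_{i+1}-k_i$, then
\begin{equation}\label{eq:telescope}
P^n-U^n=\sum_{i=0}^{J-1}P^{n-k_{i+1}}\big(P^{\ell_i}-U^{\ell_i}\big)U^{k_i}.
\end{equation}

\subsection{Preliminaries from smooth ergodic theory}\label{sec:pesin}

For $\lambda\ge0$ and almost every $x$, let $E_\lambda(x)$ be the sum of the Oseledets subspaces with exponent less than $-\lambda$, and let $E'_\lambda(x)$ be the sum of the others. By the Oseledets theorem, for every $\delta>0$ there is $C(x)<\infty$ with
\begin{equation}\label{eq:Oseledets}
|DT^{-\ell}(x)v|\le C(x)e^{(\lambda+\delta)\ell}|v|\qquad\text{for all }v\in E'_\lambda(x),\ \ell\ge0 .
\end{equation}
Here and below $C(x)$ is a measurable, almost everywhere finite function that may change from line to line.

We use the following classical results. They hold for every volume-preserving $C^2$ diffeomorphism, and so also for $T^{-1}$.

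\begin{proposition}\label{prop:pesin}
Fix $\lambda\ge0$.
\begin{enumerate}
\item[(i)] \emph{(Stable manifolds \cite{Pesin76,Ruelle}.)} For almost every $x$, the set $W_\lambda(x)$ is an injectively immersed $C^{1,1/2}$ manifold. It depends on $\lambda$ only through $E_\lambda(x)$, and it is $\{x\}$ if $E_\lambda(x)=0$. Near $x$ it has a $C^1$ parametrization
\[
\gamma_x(w)=x+w+O(|w|^{3/2}),\qquad w\in E_\lambda(x),\ |w|<r_0(x),
\]
which is measurable in $(x,w)$. If all exponents on $E_\lambda(x)$ are less than $-\mu$, then
\[
|T^jx-T^j\gamma_x(w)|\le C(x)e^{-\mu j}|w|\qquad\text{for all }j\ge0 .
\]
If $y\in W_\lambda(x)$, the distance from $T^jx$ to $T^jy$ inside $W_\lambda(T^jx)$ tends to zero.

\item[(ii)] \emph{(Conditional measures \cite{Pesin76,LS,LY2}, \cite[Ch.~8]{BarreiraPesin}.)} There is a measurable partition $\xi$ such that, for almost every $x$, the atom $\xi(x)$ is a relatively compact neighborhood of $x$ in $W_\lambda(x)$. The conditional measure $m_x$ of $m$ on $\xi(x)$ is absolutely continuous with respect to the volume of $W_\lambda(x)$.

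\item[(iii)] \emph{(Holonomy \cite{Pesin76,PughShub}, \cite[Ch.~8]{BarreiraPesin}.)} The set where no exponent vanishes is, up to a null set, a countable disjoint union of measurable sets $R$ with the following property. There are a smooth disc $\Sigma$ and a measurable map $b:R\to\Sigma$ with $b(y)\in W^s(y)$ such that, for each unstable manifold $W$, the image under $b$ of the volume of $W$ restricted to $R\cap W$ is absolutely continuous with respect to the volume of $\Sigma$.

\item[(iv)] \emph{(Pinsker $\sigma$-algebra \cite{Pesin77}, \cite[Theorem B]{LY1}.)} The $\sigma$-algebra $\B_0$ is the Pinsker $\sigma$-algebra of $T$. In particular it contains every invariant set.

\item[(v)] \emph{(Bernoulli property \cite{Pesin77}.)} The restriction of $T$ to a chaotic component $A$ is Bernoulli. Hence every $\B_0$-measurable function is constant on $A$.
\end{enumerate}
\end{proposition}

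In (iii), the sets $R$ are small pieces of Pesin blocks, and $b$ is the holonomy along local stable manifolds onto a transversal.

Note that $g$ is $\B_\lambda$-measurable if and only if there is a set $\Omega$ of full measure such that $g(x)=g(y)$ whenever $x,y\in\Omega$ and $y\in W_\lambda(x)$.

\begin{lemma}\label{lem:filtration}
\begin{enumerate}
\item[(a)] $U$ preserves $L^2(\B_\lambda)$, and $\Pi_\lambda$ is the identity for $\lambda\ge\Lambda$.
\item[(b)] $\Pi_\mu\to\Pi_\lambda$ strongly as $\mu\downarrow\lambda$. If $\lambda>0$ and $-\lambda$ is an exponent only on a null set, the same holds as $\mu\uparrow\lambda$.
\item[(c)] Let $\xi$ be as in Proposition~\ref{prop:pesin}(ii), and let $\xi_j=T^{-j}\xi$. A function that is measurable with respect to every $\xi_j$, $j\ge0$, is $\B_\lambda$-measurable.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $TW_\lambda(x)=W_\lambda(Tx)$. Also $|T^nx-T^ny|\ge e^{-\Lambda n}|x-y|$, so $W_\lambda(x)=\{x\}$ for $\lambda\ge\Lambda$. This gives (a).

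Since $W_\lambda(x)=\bigcup_{\mu>\lambda}W_\mu(x)$, we have $\B_\lambda=\bigcap_{\mu>\lambda}\B_\mu$, and the first part of (b) follows. For $\mu<\lambda$, let $\Omega_\mu$ be the invariant set on which no exponent lies in $[-\lambda,-\mu)$. There $W_\mu=W_\lambda$ almost everywhere, so $g\one_{\Omega_\mu}\in L^2(\B_\mu)$ for every $g\in L^2(\B_\lambda)$. By hypothesis $m(\Omega_\mu)\to1$ as $\mu\uparrow\lambda$. This proves the second part.

For (c), Poincar\'e recurrence shows that for almost every $x$ there is $r>0$ such that, for infinitely many $j$, the atom $\xi(T^jx)$ contains the ball of radius $r$ about $T^jx$ in its leaf. By Proposition~\ref{prop:pesin}(i), each $y\in W_\lambda(x)$ then lies in some $\xi_j(x)$.
\end{proof}

\subsection{The part of the datum that survives}

We first show that diffusion has no effect as long as the inviscid solution stays a little below the frequency $\eps^{-1}$.

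\begin{lemma}\label{lem:compare}
Let $\delta>0$ and $S<\infty$. There is $C$ such that for all small $\nu$, all $n\le SL$ and all $|g|\le1$,
\[
\|P^ng-U^ng\|_1\le C\Big(\max_{0\le k\le n}D\big(U^kg,\eps^{-1+\delta}\big)+\eps^{\delta/2}\Big).
\]
The same holds with $P^*$ and $U^{-1}$ in place of $P$ and $U$.
\end{lemma}

\begin{proof}
Use \eqref{eq:telescope} with $\ell_i\le\delta L/(2\Lambda)$. For small $\nu$ we can do so with $J\le4\Lambda S/\delta+1$. If $\Lip(G)\le\eps^{-1+\delta}$, then by \eqref{eq:close} the $i$th term, applied to $g$, has $L^1$ norm at most
\[
2\|U^{k_i}g-G\|_1+\eps^\delta e^{\Lambda\ell_i}\le2\|U^{k_i}g-G\|_1+\eps^{\delta/2}.
\]
Take the infimum over $G$ and sum over $i$. The adjoint case is identical.
\end{proof}

In particular, for an invariant set $A$ and any $S<\infty$,
\begin{equation}\label{eq:noleak}
\lim_{\nu\to0}\ \max_{j\le SL}\big\|(P^*)^j\one_A-\one_A\big\|_1=0 .
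\end{equation}

\begin{proposition}\label{prop:survive}
Let $\lambda>0$ and $g\in L^2(\B_\lambda)$. If $\limsup_{\nu\to0}n/L<1/\lambda$, then $\|P^ng-U^ng\|_2\to0$.
\end{proposition}

\begin{proof}
By density and linearity we may assume $|g|\le1$, and then it is enough to prove convergence in $L^1$. Choose $S>\limsup n/L$ and $\delta>0$ with $(\lambda+\delta)S\le1-\delta$. For $N=\lfloor SL\rfloor$ and small $\nu$ we have $n\le N$ and $e^{(\lambda+\delta)N}\le\eps^{-1+\delta}$. The claim follows from Lemmas~\ref{lem:frequency} and~\ref{lem:compare}.
\end{proof}

\subsection{The part of the datum that is dissipated}

The next lemma treats a long inviscid stage followed by a short diffusive one.

\begin{lemma}\label{lem:lastblock}
Let $\lambda>0$, and let $g\in L^2$ satisfy $\Pi_\lambda g=0$. If $k=k_\nu$ and $\ell=\ell_\nu$ are nonnegative integers with
\begin{equation}\label{eq:kl}
\lambda(k+\ell)\ge L,\qquad \lambda k\ge\Lambda\ell,
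\end{equation}
then $\|P^{\ell+1}U^kg\|_2\to0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:filtration}(c), the orthogonal complement of $L^2(\B_\lambda)$ lies in the closed linear span of the functions $h-\EE[h|\xi_j]$ with $|h|\le1$ and $j\ge0$. We may therefore assume that $g$ is one of them. As $g$ is then bounded, it suffices to prove convergence in $L^1$.

Let $\pi$ be the law of a pair $(x,y)$ obtained by choosing an atom of $\xi_j$ according to $m$ and then choosing $x$ and $y$ independently from its conditional measure. Then $y\in W_\lambda(x)$ for $\pi$-almost every pair, and so
\begin{equation}\label{eq:contract}
|T^ix-T^iy|=o(e^{-\lambda i})\qquad\text{as }i\to\infty .
\end{equation}
Given $|\psi|\le1$, let $\Psi=\big((P^*)^{\ell+1}\psi\big)\circ T^k$. We have
\[
\langle P^{\ell+1}U^kg,\psi\rangle=\langle g,\Psi\rangle=\int h(x)\big(\Psi(x)-\Psi(y)\big)\dee\pi .
\]
Using \eqref{eq:modulus*} and taking the supremum over $\psi$ gives
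\[
\|P^{\ell+1}U^kg\|_1\le\int\min\Big\{2,\ \Lambda\eps^{-1}|T^{k+\ell}x-T^{k+\ell}y|+\Lambda e^{\Lambda\ell}|T^kx-T^ky|\Big\}\dee\pi .
\]
By \eqref{eq:kl}, we have $k\to\infty$, $\eps^{-1}\le e^{\lambda(k+\ell)}$ and $e^{\Lambda\ell}\le e^{\lambda k}$. The integrand therefore tends to zero by \eqref{eq:contract}, and dominated convergence applies.
\end{proof}

\begin{proposition}\label{prop:dissipate}
Let $\lambda_0>0$, and let $g\in L^2$ satisfy $\Pi_{\lambda_0}g=0$. If $n\ge L/\lambda_0+3$, then $\|P^ng\|_2\to0$.
\end{proposition}

\begin{proof}
We may assume $\lambda_0<\Lambda$, since otherwise $g=0$. Put $\delta=\lambda_0/(4\Lambda)$ and $\lambda_j=(1+\delta)^j\lambda_0$. By Lemma~\ref{lem:filtration}(a), $g$ is the finite sum of the layers
\[
g_j=(\Pi_{\lambda_{j+1}}-\Pi_{\lambda_j})g,\qquad \lambda_j<\Lambda .
\]
Fix $j$, and let
\[
k=\lceil(1-\delta)L/\lambda_j\rceil,\qquad \ell=\lceil\delta L/\lambda_j\rceil .
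\]
The layer $g_j$ is $\B_{\lambda_{j+1}}$-measurable, and $\lambda_{j+1}k/L\to1-\delta^2<1$. Proposition~\ref{prop:survive} therefore gives $\|P^kg_j-U^kg_j\|_2\to0$.

On the other hand $\Pi_{\lambda_j}g_j=0$. We have $\lambda_j(k+\ell)\ge L$, $\lambda_jk\ge3L/4$ and $\Lambda\ell\le L/4+\Lambda$, so \eqref{eq:kl} holds for small $\nu$. Lemma~\ref{lem:lastblock} gives $\|P^{\ell+1}U^kg_j\|_2\to0$.

Combining the two limits, $\|P^{k+\ell+1}g_j\|_2\to0$. Since $k+\ell+1\le L/\lambda_0+3\le n$ and $P$ is a contraction, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
We have $n/L\to2s=1/\lambda$. Fix $0<\mu<\lambda<\mu'$ and write
\[
f_0=\Pi_\mu f_0+(\Pi_{\mu'}-\Pi_\mu)f_0+(f_0-\Pi_{\mu'}f_0).
\]
Proposition~\ref{prop:survive} applies to the first term and Proposition~\ref{prop:dissipate} to the third. Hence
\[
\limsup_{\nu\to0}\|P^nf_0-U^n\Pi_\lambda f_0\|_2\le\|(\Pi_{\mu'}-\Pi_\mu)f_0\|_2+\|(\Pi_\lambda-\Pi_\mu)f_0\|_2 .
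\]
By Lemma~\ref{lem:filtration}(b), the right-hand side tends to zero as $\mu,\mu'\to\lambda$. This is \eqref{eq:profile}. The statement at the time $s|\log\nu|$ follows because $\|f^\nu(t)\|_2$ is nonincreasing in $t$.
\end{proof}

\subsection{Uniform dissipation}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}(a)]
If $\|f_0\|_p\le1$ with $p<\infty$, the part of $f_0$ where $|f_0|>K$ has $L^2$ norm at most $K^{1-p/2}$. It is therefore enough to treat $p=\infty$. For bounded functions we may replace $L^2(A)$ by $L^1(A)$. By duality, we must show that
\begin{equation}\label{eq:goal}
\langle P^nf,g\rangle-\frac1{m(A)}\int_Af\dee m\int_Ag\dee m\to0
\end{equation}
along any sequence $\nu\to0$ and for any $\nu$-dependent functions with $|f|\le1$ and $|g|\le\one_A$.

Since $n/L\to2s>1/\chi^++1/\chi^-$, we can choose $0<\mu^\pm<\chi^\pm$ and $0<\kappa\le1/(10\Lambda)$ with $2s>1/\mu^++1/\mu^-+2\kappa$. Let $q$, $f_1$ and $g_1$ be as in Lemma~\ref{lem:removal}. For small $\nu$ we can write
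\[
n-2q-2=n_1+n_2,\qquad n_1\ge L/\mu^+,\quad n_2\ge L/\mu^- .
\]
By Lemma~\ref{lem:removal},
\[
\langle P^nf,g\rangle=\langle P^{n_1+n_2}f_1,g_1\rangle=\langle F,G\rangle+o(1),\qquad F=f_1\circ T^{-n_1},\quad G=g_1\circ T^{n_2}.
\]

We check the hypotheses of Lemma~\ref{lem:independence}. The functions $f_1$ and $g_1$ have Lipschitz constant at most $\Lambda/\eps$. No exponent on $A$ lies in $[-\mu^-,0)$, so $W^s(x)=W_{\mu^-}(x)$ for almost every $x\in A$. For such $x$ and every $y\in W^s(x)$,
\[
|G(x)-G(y)|\le\Lambda\eps^{-1}|T^{n_2}x-T^{n_2}y|=\eps^{-1}o(e^{-\mu^-n_2})\to0 .
\]
In the same way, $F(x)-F(y)\to0$ for $y\in W^u(x)$. Thus
\[
\int_AFG\dee m=\frac1{m(A)}\int_Af_1\dee m\int_Ag_1\dee m+o(1),
\]
where we used that $A$ is invariant.

Finally, $|g_1|\le(P^*)^{q+1}\one_A$, so \eqref{eq:noleak} gives $\|G\|_{L^1(A^c)}=\|g_1\|_{L^1(A^c)}\to0$. As $g_1$ and $g$ have the same integral, $\int_Ag_1=\int_Ag+o(1)$. Also $\int_Af_1=\langle f,(P^*)^{q+1}\one_A\rangle=\int_Af+o(1)$. This proves \eqref{eq:goal}.
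\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}(b)]
Split $A$ into two sets $A_1,A_2$ of equal measure, and let $g=\one_{A_1}-\one_{A_2}$. The exponents on $A$ are $\pm\chi$, so $W_\chi(x)=\{x\}$ for almost every $x\in A$. As $g$ vanishes off $A$, it is $\B_\chi$-measurable. The same is true with $T^{-1}$ in place of $T$.

Let $k=\lfloor n/2\rfloor$, $N=k+1$ and $f_0^\nu=U^{-k}g$. For $0\le j\le n$ we have $U^jf_0^\nu=U^{j-k}g$ with $|j-k|\le N$. Since $N/L\to s<1/\chi$, there is $\delta>0$ with $(\chi+\delta)N\le(1-\delta)L$ for small $\nu$. Lemma~\ref{lem:frequency}, applied to $T$ and to $T^{-1}$, gives
\[
\max_{0\le j\le n}D\big(U^jf_0^\nu,\eps^{-1+\delta}\big)\to0 .
\]
By Lemma~\ref{lem:compare}, $P^nf_0^\nu-U^nf_0^\nu$ tends to zero in $L^1$, and hence in $L^2$. Since $|U^nf_0^\nu|=\one_A$, the claim follows.
\end{proof}

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:K}]
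Apply Theorem~\ref{thm:profile} to $f_0-\bar f_0$, and let $s\to\infty$ through nonexceptional values. By Lemma~\ref{lem:filtration}(b) and the monotonicity of the energy,
\[
\lim_{s\to\infty}\ \limsup_{\nu\to0}\big\|f^\nu(s|\log\nu|)-\bar f_0\big\|_2=\|\Pi_0f_0-\bar f_0\|_2 .
\]
This proves the first assertion. Parts (a) and (b) follow from Proposition~\ref{prop:pesin}(iv), because $T$ has zero entropy exactly when $\Pi_0$ is the identity. Under the hypothesis of (c), $\Pi_0f_0$ is constant for every bounded $f_0$. Hence $T$ has the Kolmogorov property, which implies mixing of all orders \cite{CFS}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:2D}]
Assume (a). By Ruelle's inequality \cite{RuelleIneq} the top exponent is positive, and the two exponents sum to zero. Thus $\T^2$ is a chaotic component, and Theorem~\ref{thm:uniform}(a) gives (c). Next, (c) implies (b) because bounded functions are dense in $L^2$. Finally, (b) implies the Kolmogorov property by Corollary~\ref{cor:K}, and hence (a).

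For existence, Katok \cite{Katok} constructs an area-preserving $C^\infty$ Bernoulli diffeomorphism $T$ of $\T^2$ with nonzero exponents. It is transplanted from the disc, and equals the identity outside an embedded open disc whose complement carries the fundamental group. It therefore acts trivially on $\pi_1(\T^2)$ and is smoothly isotopic to the identity \cite{EarleEells}. By Moser's theorem \cite{Moser}, the isotopy may be taken area preserving. Reparametrize it to be constant near its endpoints. Its generator, extended periodically in time, is a smooth divergence-free field with time-one map $T$, and it satisfies (a).
\end{proof}

\section{Dynamics estimates}\label{sec:dynamics}

This section contains the two consequences of absolute continuity that we need.

\subsection{Sliding along leaves}

Fix $\lambda\ge0$ and $r>0$. Choose $x$ according to $m$, and then choose $w$ uniformly in the ball of radius $r$ in $E_\lambda(x)$. Put $y=\gamma_x(w)$, with the convention that $\gamma_x(w)=x$ when $|w|\ge r_0(x)$. We call $(x,y)$ the \emph{$r$-pair} of $W_\lambda$.

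\begin{lemma}\label{lem:slide}
As $r\to0$, the law of $y$ converges to $m$ in total variation. Consequently
\begin{equation}\label{eq:slide}
\sup_{F}\ \EE|F(x)-F(y)|\to0,
\end{equation}
where the supremum is over all Borel functions that are $\B_\lambda$-measurable and bounded by one.
\end{lemma}

\begin{proof}
Let $\xi$ and $m_x$ be as in Proposition~\ref{prop:pesin}(ii). Write $m_x=\rho\,\vol$ on $\xi(x)$, and let $k=\dim E_\lambda(x)$, which is constant on atoms. On atoms with $k=0$ we have $y=x$, and everything below is trivial.

Almost every $x$ is a Lebesgue point of $\rho$ in its leaf, with $\rho(x)>0$. For such $x$ and small $r$, the set $\xi(x)\cap B(x,r)$ is a $C^1$ disc tangent to $E_\lambda(x)$. Let $K_r(x,\cdot)$ be the normalized restriction of $m_x$ to $B(x,r)$. By the Lebesgue point property, the total variation distance between $K_r(x,\cdot)$ and the law of $\gamma_x(w)$ tends to zero. By dominated convergence, it suffices to prove the first claim for the measure $\int K_r(x,\cdot)\dee m(x)$.

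By Fubini's theorem on each atom, this measure has density
\[
p_r(z)=\int_{B(z,r)}\frac{\dee m_z(x)}{m_z(B(x,r))}
\]
with respect to $m$. Let $z$ be a Lebesgue point as above. The balls $B(x,r)$ in the integrand lie in $B(z,2r)$, and so
\[
m_z(B(x,r))=(1+o(1))\,\rho(z)\,\omega_kr^k
\]
uniformly for $x\in\xi(z)\cap B(z,r)$. Here $\omega_k$ is the volume of the unit ball of $\R^k$. Hence $p_r\to1$ almost everywhere. Since $\int p_r\dee m=1$, Scheff\'e's lemma gives $p_r\to1$ in $L^1$.

For \eqref{eq:slide}, let $\Omega$ be a Borel set of full measure within which $F$ is constant along the leaves. Then $F(x)=F(y)$ whenever $x,y\in\Omega$. The probability that $y\notin\Omega$ is at most the total variation distance between $m$ and the law of $y$, which does not depend on $F$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:independence}}

It suffices to show that every subsequence has a further subsequence along which the conclusion holds. Let $\xi^s$ and $\xi^u$ be the partitions of Proposition~\ref{prop:pesin}(ii) for $W^s$ and $W^u$, and let $m_x^u$ be the conditional measures of $\xi^u$. Up to a null set, the invariant set $A$ is a union of atoms of each of these partitions and of their iterates. By the hypotheses and dominated convergence, for every $j\ge0$,
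\begin{equation}\label{eq:almost}
F_i-\EE[F_i|\xi^u]\to0,\qquad G_i-\EE[G_i|T^{-j}\xi^s]\to0\qquad\text{in }L^1(A).
\end{equation}

Pass to a subsequence along which $G_i$ converges weak-$*$ in $L^\infty(A)$ to some $G_\infty$. By \eqref{eq:almost}, $\one_AG_\infty$ is measurable with respect to every $T^{-j}\xi^s$. By Lemma~\ref{lem:filtration}(c) and Proposition~\ref{prop:pesin}(v), $G_\infty$ equals a constant $c$ on $A$. Note that $c=\lim_i m(A)^{-1}\int_AG_i\dee m$.

We claim that, along a further subsequence, $\EE[G_i|\xi^u]$ converges almost everywhere on $A$. Take the countably many triples $(R,\Sigma,b)$ of Proposition~\ref{prop:pesin}(iii). By a diagonal argument we may assume that $G_i|_\Sigma$ converges weak-$*$ in $L^\infty(\Sigma,\vol)$ for each $\Sigma$. Since $b(y)\in W^s(y)$, we have $G_i(y)-G_i(b(y))\to0$ for almost every $y\in R\cap A$. Hence, for almost every $x\in A$,
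\[
\int_RG_i\dee m_x^u=\int_RG_i\circ b\dee m_x^u+o(1)=\int_\Sigma G_i\,k_{x,R}\dee\vol+o(1).
\]
Here $k_{x,R}\in L^1(\Sigma)$ is the density of the image of $m_x^u|_R$ under $b$, which exists by Proposition~\ref{prop:pesin}(ii) and (iii). The right-hand side converges as $i\to\infty$. The left-hand side is bounded by $m_x^u(R)$, and these numbers sum to one. Summing over $R$ proves the claim.

The sequence $\EE[G_i|\xi^u]$ converges weak-$*$ to $c$ on $A$. By the claim it converges to $c$ in $L^1(A)$. Using \eqref{eq:almost} once more,
\[
\int_AF_iG_i\dee m=\int_AF_i\,\EE[G_i|\xi^u]\dee m+o(1)=c\int_AF_i\dee m+o(1).
\]
This proves the lemma. \qed

\section{Proof of the frequency and noise removal lemmas}\label{sec:blocks}

\subsection{Proof of Lemma~\ref{lem:frequency}}

We first treat one block. Its length is small compared with the logarithm of the current frequency, so that the dynamics is almost linear at the relevant scale.

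\begin{lemma}\label{lem:oneblock}
Let $\lambda\ge0$, $\eta\in(0,1]$ and $\delta>0$. For $N\in\N$, let $F_N$ be $\B_\lambda$-measurable with $|F_N|\le1$, let $M_N\ge e^{4\Lambda\eta N}$, and let $\ell_N\in[0,\eta N]$ be an integer. If $D(F_N,M_N)\to0$ as $N\to\infty$, then
\[
D\big(U^{\ell_N}F_N,\ M_Ne^{\lambda\ell_N+\delta N}\big)\to0 .
\]
\end{lemma}

\begin{proof}
We drop the index $N$. Choose $G$ with $|G|\le1$, $\Lip(G)\le M$ and $\|F-G\|_1\to0$. Put
\[
F'=U^\ell F,\qquad H=U^\ell G=G\circ T^{-\ell},\qquad r=M^{-1}e^{-\lambda\ell-\delta N/2}.
\]
Then $F'$ is $\B_\lambda$-measurable and $\|F'-H\|_1\to0$. Let $x$ be distributed according to $m$, and let $h$ be independent and uniform in the ball of radius $r$ in $\R^d$. We will show that
\begin{equation}\label{eq:shift}
\EE|H(x+h)-H(x)|\to0 .
\end{equation}
This suffices. Indeed, the average of $H$ over balls of radius $r$ is then close to $F'$ in $L^1$. It is bounded by one, and its Lipschitz constant is at most $C_d/r\le Me^{\lambda\ell+\delta N}$ for large $N$.

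Write $h=h_1+h_2$ with $h_1\in E_\lambda(x)$ and $h_2\in E'_\lambda(x)$, so that $|h_1|+|h_2|\le C(x)r$. We compare $H(x+h)$ with $H(\gamma_x(h_1))$, and then $H(\gamma_x(h_1))$ with $H(x)$.

\emph{The slow directions.} Fix a typical $x$, and take $N$ large. Expand $T^{-\ell}$ at $x$, using Lemma~\ref{lem:noise}(a) and $\gamma_x(h_1)=x+h_1+O(r^{3/2})$. This gives
\[
\big|T^{-\ell}(x+h)-T^{-\ell}\gamma_x(h_1)\big|\le|DT^{-\ell}(x)h_2|+C(x)e^{\Lambda\ell}r^{3/2}.
\]
We apply \eqref{eq:Oseledets} with $\delta/4$, and use $\ell\le N$ and $r\le1/M$. We obtain
\begin{align*}
|H(x+h)-H(\gamma_x(h_1))|&\le C(x)\big(Me^{(\lambda+\delta/4)\ell}r+M^{-1/2}e^{\Lambda\ell}\big)\\
&\le C(x)\big(e^{-\delta N/4}+e^{-\Lambda\eta N}\big).
\end{align*}
By dominated convergence, $\EE|H(x+h)-H(\gamma_x(h_1))|\to0$.

\emph{The fast directions.} For $K\ge1$, let $\Omega_K$ be the set of $x$ at which the projection onto $E_\lambda(x)$ along $E'_\lambda(x)$ has norm at most $K$. Given $x\in\Omega_K$, we have $|h_1|\le Kr$ and $|h_2|\le(K+1)r$. Hence the law of $h_1$ is at most a constant $C_K$ times the uniform law on the ball of radius $Kr$ in $E_\lambda(x)$. If $(x,y)$ is the $Kr$-pair of $W_\lambda$, it follows that
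\[
\EE|H(\gamma_x(h_1))-H(x)|\le2m(\Omega_K^c)+C_K\,\EE|H(y)-H(x)| .
\]
By Lemma~\ref{lem:slide},
\begin{align*}
\EE|H(y)-H(x)|&\le\EE|H(y)-F'(y)|+\EE|F'(y)-F'(x)|+\EE|F'(x)-H(x)|\\
&\le2\|F'-H\|_1+o(1),
\end{align*}
which tends to zero. Letting $N\to\infty$ and then $K\to\infty$ proves \eqref{eq:shift}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:frequency}]
Let $k=k_N\in[0,N]$ be any sequence of integers. Put $\eta=\min\{1,\delta/(8\Lambda)\}$ and $J=\lceil2/\eta\rceil$. For large $N$, we can write $k$ as a sum of $J$ integers in $[0,\eta N]$. We have $D(g,e^{\delta N/2})\to0$ and $e^{\delta N/2}\ge e^{4\Lambda\eta N}$. Apply Lemma~\ref{lem:oneblock} $J$ times, with $\delta/(2J)$ in place of $\delta$. The result is
\[
D\big(U^kg,\ e^{\lambda k+\delta N}\big)\to0 .
\]
Since $\lambda k\le\lambda N$ and the sequence $k_N$ was arbitrary, the lemma follows.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:removal}}

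For almost every $x\in A$ we have $\R^d=E^s(x)\oplus E^u(x)$, where $E^s$ and $E^u$ are the sums of the Oseledets subspaces with negative and positive exponents. In this proof $\gamma_x$ parametrizes $W^u(x)$ over $E^u(x)$. Put
\[
\mu=\tfrac12\min\{\chi^+,\chi^-\},\qquad \sigma=\mu\kappa/2,\qquad r=\eps^{1-\sigma}.
\]
Since $\mu\le\Lambda$ and $\Lambda\kappa\le1/10$, we have
\begin{equation}\label{eq:sizes}
\sigma\le\tfrac1{20},\qquad e^{-\mu q}\le\eps^{2\sigma},\qquad e^{\Lambda q}\le C\eps^{-1/10}.
\end{equation}

\emph{Step 1: reduction to one block.} Use \eqref{eq:telescope} with $\ell_i\le\sigma L/(5\Lambda)$ and with $J$ bounded independently of $\nu$. It suffices to show that each term
\[
I=\big\langle(P^\ell-U^\ell)U^kf_1,\ G\big\rangle,\qquad G=(P^*)^jg_1,\quad k+\ell+j=n,
\]
tends to zero uniformly. Let $F=U^{k+\ell}f_1$ and $v=R_\ell^+\circ T^{-\ell}$, so that $X_\ell(T^{-\ell}z)=z+v(z)$. By \eqref{eq:rep} and a change of variables,
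\begin{equation}\label{eq:I}
I=\EE\int_{\T^d}F(z)\,\Theta(z)\dee m(z),\qquad \Theta(z)=G(z+v(z))-G(z).
\end{equation}

The complement of $A$ contributes $o(1)$ to \eqref{eq:I}. Indeed, $|G|\le(P^*)^{j+q+1}\one_A$ and $A$ is invariant, so
\[
\EE\int_{A^c}|\Theta|\dee m\le\int_{A^c}\Big((P^*)^{\ell+j+q+1}\one_A+(P^*)^{j+q+1}\one_A\Big)\dee m,
\]
which tends to zero by \eqref{eq:noleak}.

By Lemma~\ref{lem:noise}, $\EE\|v\|_{C^1}\le\eps e^{2\Lambda\ell}\le\eps^{1-2\sigma/5}$. Outside an event of probability at most $\eps^{\sigma/10}$ we therefore have
\begin{equation}\label{eq:v}
\|v\|_{C^1}\le\eps^{1-\sigma/2}.
\end{equation}
We fix a realization of the noise satisfying \eqref{eq:v}, and show that $\int_AF\Theta\dee m\to0$. In Steps 2 and 3, $x$ is a typical point of $A$ and $\nu$ is small depending on $x$. All bounds there are independent of $f$, $g$, $k$, $\ell$, $j$ and the realization.

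\emph{Step 2: $F$ is almost constant on unstable discs.} Let $w\in E^u(x)$ with $|w|\le r$, and let $y=\gamma_x(w)$. By Proposition~\ref{prop:pesin}(i) for $T^{-1}$,
\[
|T^{-i}x-T^{-i}y|\le C(x)e^{-\mu i}r\qquad\text{for all }i\ge0 .
\]
Since $F=(P^{q+1}f)\circ T^{-k-\ell}$, the bounds \eqref{eq:modulus} and \eqref{eq:sizes} give
\begin{equation}\label{eq:Fflat}
|F(x)-F(y)|\le C(x)\big(\eps^{-1}e^{-\mu q}r+e^{\Lambda q}r\big)\le C(x)\eps^{\sigma}.
\end{equation}

\emph{Step 3: $\Theta$ has small averages on unstable discs.} The function $G$ has the form $(P^*)^{q+1}g'$ with $|g'|\le1$. It therefore satisfies \eqref{eq:modulus*}, and $\Lip(G)\le\Lambda/\eps$. With $w$ and $y$ as above,
\[
|y-x-w|\le C(x)r^{3/2},\qquad |v(y)-v(x)|\le2\eps^{1-\sigma/2}r .
\]
Both quantities are $o(\eps)$, and so
\begin{equation}\label{eq:frozen}
\Theta(y)=G(x+w+v(x))-G(x+w)+o(1).
\end{equation}
Write $v(x)=v^s+v^u$ with $v^s\in E^s(x)$ and $v^u\in E^u(x)$. By \eqref{eq:v}, both parts have length at most $C(x)\eps^{1-\sigma/2}$, which is $o(r)$.

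The stable part does not affect $G$. To see this, let $z=x+w+v^u$. The points $z$ and $z+v^s$ are within $2r$ of $x$, and $|DT^q(x)v^s|\le C(x)e^{-\mu q}|v^s|$. Expanding $T^q$ at $x$ gives
\[
|T^q(z+v^s)-T^qz|\le C(x)\big(e^{-\mu q}\eps^{1-\sigma/2}+e^{\Lambda q}r^2\big).
\]
Hence, by \eqref{eq:modulus*} and \eqref{eq:sizes},
\begin{equation}\label{eq:stablepart}
|G(z+v^s)-G(z)|\le C(x)\big(\eps^{3\sigma/2}+\eps^{9/10-2\sigma}+\eps^{9/10-\sigma}\big)=o(1).
\end{equation}

The unstable part disappears on averaging. If $w$ is uniform in the ball of radius $r$ in $E^u(x)$, the laws of $w$ and $w+v^u$ differ in total variation by at most $C_d|v^u|/r$. Thus
\begin{equation}\label{eq:unstablepart}
\big|\EE_w\big[G(x+w+v^u)-G(x+w)\big]\big|\le C(x)\eps^{\sigma/2}.
\end{equation}
Combining \eqref{eq:frozen}, \eqref{eq:stablepart} and \eqref{eq:unstablepart}, we find that for almost every $x\in A$,
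\begin{equation}\label{eq:average}
\EE_w\,\Theta(\gamma_x(w))\to0 .
\end{equation}

\emph{Step 4: conclusion.} Let $(x,y)$ be the $r$-pair of $W^u$. We apply Lemma~\ref{lem:slide} to $T^{-1}$, noting that $\one_A$ is constant along unstable manifolds by Proposition~\ref{prop:pesin}(iv). Together with \eqref{eq:Fflat} and dominated convergence, it gives
\begin{align*}
\int_AF\Theta\dee m&=\EE_{x,w}\big[\one_A(y)F(y)\Theta(y)\big]+o(1)\\
&=\int_AF(x)\,\EE_w\Theta(\gamma_x(w))\dee m(x)+o(1).
\end{align*}
The last integral tends to zero by \eqref{eq:average} and dominated convergence. The pointwise bounds used depend only on $x$ and $\nu$, so the convergence has the required uniformity. \qed

\appendix

\section{Stochastic flow estimates}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:noise}]
Let $K\ge1$ bound the first two spatial derivatives of $u$. Part (a) follows from Gr\"onwall's inequality for the first and second variational equations.

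For (b), we work with lifts to $\R^d$. For each Brownian path, $X_t-\sqrt{2\nu}B_t$ is the flow of the divergence-free field $u(t,\cdot+\sqrt{2\nu}B_t)$. In particular $X_t$ is a volume-preserving $C^2$ diffeomorphism. Put $Z_n=\sup_{t\le n}|B_t|$. By Gr\"onwall's inequality,
\[
\|X_t-\phi_t\|_\infty\le\sqrt{2\nu}\,Z_ne^{Kt}\qquad\text{for }t\le n .
\]
The difference $Y=DX_t-D\phi_t$ vanishes at $t=0$ and solves
\[
\partial_tY=Du(t,X_t)\,Y+\big(Du(t,X_t)-Du(t,\phi_t)\big)D\phi_t .
\]
Hence $\|DX_n-D\phi_n\|_\infty\le Kn\sqrt{2\nu}\,Z_ne^{2Kn}$. The inverse maps solve the time-reversed equations, with the path $B_{n-t}-B_n$, and so they obey the same bounds with $2Z_n$ in place of $Z_n$. Since $\EE Z_n\le C\sqrt n$, part (b) follows for large enough $\Lambda$.

For (c) we use Bernstein's method. By approximation we may assume that $u$ and $g$ are smooth. Let $f$ solve \eqref{eq:ad} with datum $g$, and write $\mathcal L=\partial_t+u\cdot\nabla-\nu\Delta$. Then
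\[
\mathcal Lf^2=-2\nu|\nabla f|^2,\qquad \mathcal L|\nabla f|^2\le2K|\nabla f|^2 .
\]
Let $\beta(t)=(1-e^{-2Kt})/(2K)$, so that $\beta'+2K\beta=1$ and $\beta(0)=0$. It follows that $\mathcal L\big(f^2+2\nu\beta|\nabla f|^2\big)\le0$. The maximum principle gives
\[
2\nu\beta(1)\|\nabla Pg\|_\infty^2\le\|g\|_\infty^2 .
\]
The operator $P^*$ is the solution operator for the field $-u(1-t,\cdot)$, so it satisfies the same bound.
\end{proof}

For the pulsed diffusion of Remark~\ref{rem:pulsed}, let $X_n$ be the composition of the maps $x\mapsto Tx+\sqrt{2\nu}\,\zeta_i$, $1\le i\le n$, with independent standard Gaussian vectors $\zeta_i$. Then \eqref{eq:rep} holds, (a) and (b) follow from the discrete Gr\"onwall inequality, and (c) follows from the gradient bound for the heat kernel.

\end{document}
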